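\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ph}{\varphi}
\newcommand{\tm}{\widetilde m}
\newcommand{\tmu}{\widetilde\mu}
\newcommand{\ent}{\mathrm H}

\begin{document}

\title{Affine Buildings and Joinings of Apartment Shifts}
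\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the joinings of the translation actions on the apartments of
compact quotients of irreducible affine buildings of dimension at least two,
exotic buildings included. An ergodic joining of two such actions is either the
product or is induced by an isomorphism of the buildings which makes the two
groups commensurable. In particular, the nontrivial measurable factors of such
an action correspond to overlattices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be an $\tilde A_2$ group, acting simply transitively on the vertices of
a triangle building of order $q$ with boundary $\Om$. Ramagge and
Robertson~\cite{RR} (see~\cite{CR} for a correction) proved that if $q\geq3$
then $L^\infty(\Om)\rtimes\G$ is the hyperfinite factor of type
$\mathrm{III}_{1/q^2}$. This factor therefore retains nothing of $\G$ except $q$.
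Their argument uses the action of $\ZZ^2$ by translation on labelled apartments,
whose finite orbits are the doubly periodic apartments. This action preserves a
natural probability measure, and we call it the apartment shift. A single
translation in a regular direction is a mixing Markov shift, hence
Bernoulli~\cite{FO}, and its entropy depends on $\G$ only through $q$. We show
that the action as a whole behaves in the opposite way. Every measurable relation
between two apartment shifts comes from the geometry of the buildings.

We work with arbitrary cocompact lattices on thick, locally finite, irreducible
affine buildings of dimension at least two. Theorem~\ref{main} asserts that an
ergodic joining of two apartment shifts of the same type is either the product
measure or is induced by a translation together with an isomorphism of the
buildings which makes the lattices commensurable. It also asserts that a pairwise
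independent joining of any number of apartment shifts is the product. In
\S\ref{applications} we deduce that the nontrivial measurable factors of an
apartment shift are exactly the shifts of its overlattices. We then return to
$\tilde A_2$ groups. The hyperfinite factor built from pairs of opposite boundary
points carries a gauge action of the $2$-torus, and Corollary~\ref{gauge} shows
that this action determines the triangle presentation.

Apartment shifts were studied by Mozes~\cite{Moz} for $p$-adic groups and by
Robertson and Steger~\cite{RS} for triangle buildings. For arithmetic lattices,
joinings of higher rank diagonal actions were classified by Einsiedler and
Lindenstrauss~\cite{EL} in characteristic zero, and by Einsiedler, Lindenstrauss
and Mohammadi~\cite{ELM} in characteristic greater than three. Those proofs use
the root groups of the ambient algebraic group and measure classification
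theorems for unipotent subgroups. Neither is available for an exotic building,
whose lattices need not have any infinite linear quotient~\cite{BCL} and may be
simple~\cite{LW}. Our proof covers exotic and classical buildings together, with
no restriction on the characteristic.

Several ideas come from those works. The product structure of conditional
measures, and the plan of obtaining invariance from a pair of roots, are due to
Einsiedler and Katok~\cite{EK}; see also~\cite{Lin}. The use of entropy to show
that supports have large projections follows~\cite{EL}. The use of projectivities
in the dynamics of exotic buildings originates in~\cite{BCL}. What we add is a
geometric substitute for the commutator relations (Lemma~\ref{rectangle}), the
recovery of an isomorphism of buildings from a joining, and an argument from
convexity and property~(T) which takes the place of unipotent rigidity
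(Proposition~\ref{atom}).

\subsection{Affine Buildings}\label{buildings}

Our reference for buildings is~\cite{AB}. Fix an irreducible affine Coxeter
complex $\Si$ of dimension at least two, realized in a Euclidean space with a
special vertex at the origin. Let $Q$ be the translation subgroup of its Weyl
group. Let $P\supseteq Q$ be the group of all translations preserving the set of
walls; we identify $P$ with the set of special vertices.

A {\bf root} is a linear form $\al$ of norm one whose kernel is a wall. The
reflection in this wall is $s_\al$. A {\bf half-space} is a set
$H(\al,k)=\{\al\geq k\}$ with $k\in\al(P)$. A {\bf direction} is an open Weyl
chamber $E$ at the origin, and a {\bf sector} of direction $E$ is a set
$p+\overline E$ with $p\in P$. A root is {\bf simple} for $E$ if it is positive
on $E$ and vanishes on a face of $E$ of codimension one. A union of chambers is
{\bf convex} if it is an intersection of half-spaces.

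Call a pair of roots $(\al,\be)$ {\bf linked} if they are distinct, are not
orthogonal, and are both simple for some direction. In that case we put
\begin{equation}\label{linked}
\ga=s_\al\be=\be+\kappa\al,\qquad \kappa=-2\langle\al,\be\rangle>0,
\end{equation}
and write $\al\to\ga$. The pair $(-\al,\ga)$ is also linked, with the same
$\kappa$, and $s_{-\al}\ga=\be$.

Two roots which are neither orthogonal nor proportional span a plane whose roots
form a dihedral system with at least six elements. Every base of this system
extends to a base of the whole root system, so there is an arrow from each of its
elements to both neighbours. Irreducibility now gives two facts. Any root can be
reached from any root by a nonempty chain of arrows. Also, for each $\al$ there
is a direction for which neither $\al$ nor $-\al$ is simple.

Throughout, a {\bf building} $\D$ is thick, locally finite and of type $\Si$, and
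carries its complete system of apartments. A panel of type $s$ lies in $q_s+1$
chambers, where $q_s\geq2$ depends only on $s$. A {\bf marked apartment} is a
type-preserving isometric embedding $\ph:\Si\to\D$. These form a locally compact
space $\cF=\cF(\D)$. An {\bf embedding} of a convex set is the restriction to it
of a marked apartment. We use the following standard facts; the second follows
from the extension theorem for isometries~\cite[Theorem~5.73]{AB}.
\begin{enumerate}
\item[(B1)] The chambers on which two marked apartments agree form a convex set.
\item[(B2)] Let $R$ be convex, and let $d\not\subseteq R$ be a chamber which is
$s$-adjacent to a chamber of $R$. Each embedding of $R$ has exactly $q_s$
extensions to the convex hull of $R\cup d$, one for each choice of the image of
$d$.
\end{enumerate}

\subsection{The Boundary}

Let $\Om$ be the compact space of chambers of the spherical building $\D^\infty$
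at infinity. An isomorphism of buildings is determined by its effect on $\Om$.
A marked apartment $\ph$ and a direction $E$ determine a chamber $\ph(E)\in\Om$.
Write $\ph\sim_E\psi$ if $\ph$ and $\psi$ agree on some sector of direction $E$.
For marked apartments which agree on at least one chamber this is equivalent to
$\ph(E)=\psi(E)$.

Let $U_C(\ph)=\{\psi:\psi\sim_C\ph\}$. We topologize it so that the elements
agreeing with $\ph$ on a given sector of direction $C$ form a compact open
subset. The map $\psi\mapsto\psi(-C)$ is a homeomorphism from $U_C(\ph)$ onto the
open set of chambers opposite $\ph(C)$. Every chamber at infinity has the form
$\psi(E)$ with $\psi\in U_C(\ph)$, for a unique direction $E$. Any two chambers
at infinity have a common opposite.

We need two rigidity theorems.
\begin{enumerate}
\item[(T1)] An automorphism of a thick spherical building which fixes an
apartment, and all chambers adjacent to one chamber of that apartment, is the
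identity~\cite[Theorem~4.1.1]{Tits}.
\item[(T2)] For thick, locally finite, irreducible affine buildings of dimension
at least two, an isomorphism $\D_1^\infty\to\D_2^\infty$ which preserves the Tits
metric and is a homeomorphism is induced by a homothety
$\D_1\to\D_2$~\cite[Theorem~1.3]{Leeb}.
\end{enumerate}

\subsection{Measures on Marked Apartments}\label{measures}

Let $R\subseteq R'$ be finite convex sets. By (B2), all embeddings of $R$ have
the same number $N(R,R')$ of extensions to $R'$. Comparing adjacent chambers
shows that $N(c,R)$ is independent of the chamber $c\subseteq R$. There is thus a
Radon measure $\tm$ on $\cF$ which gives mass $1/N(c,R)$ to the set of extensions
of any embedding of $R$. It is invariant under type-preserving automorphisms of
$\D$ and under the translations $\ph\mapsto\ph(\cdot+t)$, $t\in Q$. We call its
conditional measures {\bf uniform}. Under them the $q_s$ choices in (B2) are
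equally likely.

\begin{lem}\label{uniform}
Let $\rho$ be a Radon measure on $\cF$. If the conditional measures of $\rho$
given $\ph|_H$ are uniform for every half-space $H$, then $\rho$ is a multiple of
$\tm$.
\end{lem}
\begin{proof}
Let $c,d$ be distinct $s$-adjacent chambers of $\Si$, and let $A,B$ be distinct
$s$-adjacent chambers of $\D$. Then
\[
\rho\{\ph(c)=A\}=q_s\,\rho\{\ph(c)=A,\ \ph(d)=B\}=\rho\{\ph(d)=B\}.
\]
By thickness and connectedness, $\rho\{\ph(c)=A\}$ is independent of $A$ and $c$.
In (B2) the set $R$ lies in a half-space which does not contain $d$, so the $q_s$
extensions have equal mass. This determines $\rho$ on all cylinder sets.
\end{proof}

A {\bf lattice} is a discrete group $\G$ of type-preserving automorphisms of $\D$
with finitely many orbits of chambers. Torsion is allowed. Every lattice has
property~(T)~\cite{Opp}; for $\tilde A_2$ groups see~\cite{CMS}. Finite measures
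on the compact space $Z_\G=\G\backslash\cF$ correspond to $\G$-invariant Radon
measures on $\cF$, by summation over $\G$. Let $m$ be the probability measure
corresponding to a multiple of $\tm$. Fix a subgroup $\La$ of finite index in
$Q$. The {\bf apartment shift} of $\G$ is the action of $\La$ on $(Z_\G,m)$.

The following notation is used whenever a direction $C$ has been chosen. Fix
$t\in\La\cap C$, and let $c$ be the chamber of $\overline C$ containing the
origin. The chambers $c+jt$, $j\in\ZZ$, lie in order along a minimal gallery. Let
$R_{i,j}$ be the convex hull of $c+it$ and $c+jt$, and put
\[
S_i=it+\overline C=\bigcup_{j\geq i}R_{i,j}.
\]

For a unitary $\G$-module $\cH$, let $\widehat\cH$ be the Hilbert space of
equivariant maps from the chambers of $\D$ to $\cH$. In its norm the orbit of a
chamber $A$ has weight $|\G_A|^{-1}$. Let $\Pi$ be the orthogonal projection onto
the constant maps. Define $Mf(A)$ to be the uniform average of $f(\ph(c+t))$ over
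those $\ph$ with $\ph(c)=A$. Then $M^k$ and $M^{*k}$ are the corresponding
averages for $c+kt$ and $c-kt$.

\begin{lem}\label{gap}
We have $M\Pi=\Pi M=\Pi$ and $\|M-\Pi\|<1$.
\end{lem}
\begin{proof}
Let $M_s$ average over the other $q_s$ chambers of an $s$-panel. It is
self-adjoint, with spectrum in $\{1,-1/q_s\}$, and it fixes the constant maps.
The operator $M$ is the product of the $M_s$ along a minimal gallery from $c$ to
$c+t$. Every type $s$ occurs, since $t$ has infinite order.

Suppose that $f_k$ are unit vectors with $\Pi f_k=0$ and $\|Mf_k\|\to1$. Applying
the factors of $M$ in turn gives $\|M_sf_k-f_k\|\to0$ for every $s$. Hence
$f_k(A)-f_k(B)\to0$ for all chambers $A,B$. As $\Pi f_k=0$, the $\G$-invariant
component of $f_k(A)$ tends to zero. The remaining component is almost invariant
and its norm is bounded below, contradicting property~(T).
\end{proof}

Taking $\cH$ to be trivial shows that translation by $t$ is mixing on $(Z_\G,m)$.
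In particular all products of apartment shifts are ergodic.

\subsection{Joinings}

Let $\G_i$ be a lattice on a building $\D_i$, with apartment shift $(Z_i,m_i)$,
for $1\leq i\leq n$. A {\bf joining} is a probability measure on
$Z_1\times\dots\times Z_n$ which is invariant under the diagonal action of $\La$
and has marginals $m_i$.

For $v\in P$, let $I_v$ be the set of isometric isomorphisms $g:\D_1\to\D_2$ for
which the formula
\[
(g_v\ph)(p)=g\ph(p-v)
\]
defines a map $g_v:\cF(\D_1)\to\cF(\D_2)$. This is a condition on the way $g$
permutes types. With the topology of pointwise convergence $I_v$ is locally
compact, and $\G_2$ acts on it properly and cocompactly.

Call $(g,v)$ a {\bf commensuration} if $g\in I_v$ and the group
$\G_0=\G_1\cap g^{-1}\G_2g$ has finite index in both $\G_1$ and $g^{-1}\G_2g$.
The image of the apartment shift of $\G_0$ under $\ph\mapsto(\ph,g_v\ph)$ is then
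an ergodic joining of $Z_1$ and $Z_2$. We denote it by $\mu_{g,v}$.

\section{Root Leaves in Buildings}\label{geometry}

\subsection{Leaves and Transfer Maps}

The {\bf leaf} $L_\al(\ph)$ consists of the marked apartments which agree with
$\ph$ on some half-space $H(\al,k)$. By (B1), distinct elements $\psi,\psi'$ of
the leaf agree precisely on one such half-space. We call the corresponding $k$
their {\bf level} $\ell(\psi,\psi')$, and put $\ell(\psi,\psi)=-\infty$. Then
$e^\ell$ is an ultrametric on the leaf, and the balls
\[
B_\al(\ph,k)=\{\psi:\ell(\ph,\psi)\leq k\}
\]
are compact and open. A Radon measure on the leaf which gives equal mass to balls
of equal radius is uniform on each ball.

\begin{lem}\label{two sectors}
Let $\al$ be simple for $E$, and put $S=p+\overline E$ and
$S'=p+s_\al\overline E$. Restriction is a bijection from $B_\al(\ph,\al(p))$ onto
the set of embeddings of $S\cup S'$ which extend $\ph|_S$. Two elements of this
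ball agree on $H(\al,k)$ if and only if they agree on $(S\cup S')\cap H(\al,k)$.
\end{lem}
\begin{proof}
The set $S\cup S'$ is defined by the inequalities $\be\geq\be(p)$, where
$\be\neq\al$ runs through the roots positive on $E$. So the sets
$(S\cup S')\cap H(\al,k)$, for $k\leq\al(p)$, arise from $S$ by repeating the
step in (B2), crossing one wall parallel to $\ker\al$ each time. The half-spaces
$H(\al,k)$ arise from $H(\al,\al(p))$ by adjoining the same chambers. At each
step both extensions are parametrized by the image of that chamber.
\end{proof}

Suppose that $\al$ is simple for $E$ and that $\ph\sim_E\psi$. By
Lemma~\ref{two sectors}, for each $\eta\in L_\al(\ph)$ there is a unique
$\eta'\in L_\al(\psi)$ with $\eta'\sim_{s_\al E}\eta$. We write
$\eta'=\pi_E(\eta)$, and call
\[
\pi_E:L_\al(\ph)\to L_\al(\psi)
\]
a {\bf transfer map}. It is a bijective isometry. If also
$\ph\sim_{s_\al E}\psi$, then $\pi_E(\ph)=\psi$.

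The element $\pi_E(\eta)$ depends continuously on $(\ph,\psi,\eta)$, as long as
$\ph$ and $\psi$ agree on a fixed sector of direction $E$ and $\ell(\ph,\eta)$ is
bounded above. Indeed, the conditions which characterize it then pass to limits.

\subsection{Coordinates}\label{coordinates}

Let $C=E_0,E_1,\dots,E_N=-C$ be a minimal gallery of directions. Write
$E_j=s_{\al_j}E_{j-1}$ with $\al_j$ simple for $E_{j-1}$. The $\al_j$ are the
roots positive on $C$, and $\al_j$ is also simple for $-E_j$. Given
$x_j\in L_{\al_j}(\ph)$ for $1\leq j\leq N$, define
\[
\psi^0=\ph,\qquad \psi^j=\pi_{-E_j}(x_j)\in L_{\al_j}(\psi^{j-1}).
\]
This makes sense because $\al_1,\dots,\al_{j-1}$ are positive on $-E_j$, so that
$\psi^{j-1}\sim_{-E_j}\ph$. Put $\Psi(x_1,\dots,x_N)=\psi^N$. If $x_i=\ph$ for
all $i\neq j$, then $\Psi(x_1,\dots,x_N)=x_j$.

\begin{lem}\label{Psi}
The map $\Psi:\prod_jL_{\al_j}(\ph)\to U_C(\ph)$ is a homeomorphism. It carries
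$\prod_jB_{\al_j}(\ph,\al_j(p))$ onto the set of marked apartments agreeing with
$\ph$ on $p+\overline C$. Two elements of $U_C(\ph)$ take the same value at $E_j$
if and only if their first $j$ coordinates coincide.
\end{lem}
\begin{proof}
If the $x_j$ lie in these balls, then $\psi^N$ agrees with $\psi^j$ on
$p+\overline E_j$, because $\al_i$ is positive on $E_j$ for $i>j$. Conversely,
let $\psi$ agree with $\ph$ on $p+\overline C$. By Lemma~\ref{two sectors} we can
choose the $x_j$ successively, each in exactly one way, so that $\psi^j$ agrees
with $\psi$ on $p+\overline E_j$. Then $\psi^N$ and $\psi$ agree on two opposite
sectors, so they are equal. Thus $\Psi$ is a continuous bijection between the
stated compact sets, and these exhaust the two spaces.

By (B1), elements of $U_C(\ph)$ with the same value at $E_j$ have the same values
at $E_0,\dots,E_j$. The last assertion now follows from the construction.
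\end{proof}

\subsection{Rectangles}

Let $(\al,\be)$ be linked, both roots being simple for $C$, and define
$\ga,\kappa$ by~\eqref{linked}. Put $E=s_\al C$. The root $\ga$ is simple for
$E$. On both $E$ and $s_\ga E$ we have $\al<0$ and $\be>0$. Choose also a
direction $E'$ for which $\ga$ is simple and on which $\al>0$. Then $\al>0$ on
$s_\ga E'$ as well.

For $x\in L_\al(\ph)$ and $y\in L_\be(\ph)$, put $u=\pi_C(x)\in L_\al(y)$. Then
\[
\ph\sim_{E'}x\sim_Eu\sim_{E'}y\sim_E\ph .
\]
Composing the four transfer maps gives an isometry
\[
h_{x,y}:L_\ga(\ph)\to L_\ga(x)\to L_\ga(u)\to L_\ga(y)\to L_\ga(\ph),
\]
which depends continuously on $(x,y)$. Put $a(x,y)=h_{x,y}^{-1}(\ph)$. In a
classical building $a(x,y)$ plays the part of the $\ga$-component of a
commutator.

\begin{lem}\label{rectangle}
If $x=\ph$, then $h_{x,y}$ is the identity. If $x\neq\ph$, then $a(x,\cdot)$ is a
bijection from $L_\be(\ph)$ onto $L_\ga(\ph)$ which fixes $\ph$, and
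\[
\ell\bigl(a(x,y),a(x,y')\bigr)=\ell(y,y')+\kappa\,\ell(\ph,x).
\]
\end{lem}
\begin{proof}
If $x=\ph$, then $u=y$ and the four maps cancel. Suppose $x\neq\ph$. The last two
of the four maps send $u$ to $y$ and $y$ to $\ph$. Hence $a(x,y)$ is obtained by
transferring $u$ to $L_\ga(x)$ and then to $L_\ga(\ph)$. In particular
$a(x,\ph)=\ph$.

Put $k=\ell(\ph,x)$. Since $\pi_C(\ph)=y$, we also have $\ell(y,u)=k$. Let $s$ be
the reflection in the wall $\{\al=k\}$, and define
\[
\ph_*=\begin{cases}\ph&\text{on }\{\al\leq k\},\\ x\circ s&\text{on }\{\al\geq k\},\end{cases}
\qquad
y_*=\begin{cases}y&\text{on }\{\al\leq k\},\\ u\circ s&\text{on }\{\al\geq k\}.\end{cases}
\]
These are marked apartments, since they send minimal galleries to non-stammering
galleries of the same type.

The maps $\ph_*$ and $y_*$ agree on a set $\{\al\leq k,\ \be\geq l\}$. They also
agree on a sector of direction $C$, because $x\sim_Eu$. The root of a half-space
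containing both of these sets is a nonnegative combination of $-\al$ and $\be$,
and is positive on $C$. It must therefore be $\be$. By (B1),
$y_*\in L_\be(\ph_*)$.

Choose a direction $F$ for which $\be$ is simple and on which $\al<0$. Then
$\ph_*\sim_F\ph$ and $y_*\sim_{s_\be F}y$, so $y_*=\pi_F(y)$. Thus $y\mapsto y_*$
is an isometry from $L_\be(\ph)$ onto $L_\be(\ph_*)$.

Next, $\be(sp)=\ga(p)-\kappa k$ for all points $p$. So composition with $s$ is a
bijection $L_\be(\ph_*)\to L_\ga(\ph_*\circ s)$ which increases all levels by
$\kappa k$.

Finally, on $\{\al\leq k\}$ we have $\ph_*\circ s=x$ and $y_*\circ s=u$. As
$\al<0$ on $E$ and on $s_\ga E$, the transfer maps $\pi_E$ send $y_*\circ s$ and
$u$ to the same element of $L_\ga(x)$. Hence $a(x,y)$ is the image of
$y_*\circ s$ under two transfer maps which do not depend on $y$. The lemma
follows.
\end{proof}

\section{Conditional Measures and Their Properties}

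In this section $\mu$ is an ergodic joining of $Z_1,\dots,Z_n$, with $n\geq2$. It
lifts to a Radon measure $\tmu$ on $\prod_i\cF(\D_i)$, invariant under $\La$ and
$\prod_i\G_i$. We write $z=(z_1,\dots,z_n)$ for a point of this space and apply
the constructions of \S\ref{geometry} in each coordinate. Thus
$L_\al(z)=\prod_iL_\al(z_i)$, and a level is a vector in $[-\infty,\infty)^n$.

\subsection{A Markov Property}

For a convex set $R$ containing a chamber, let $\mu_z^R$ be the conditional
probability measure of $\tmu$ given $z|_R$. We choose it to be a function of
$z|_R$.

Conditional entropies are defined as follows. Choose finitely supported functions
$f_i\geq0$ on the chambers of $\D_i$ with $\sum_{b\in\G_i}f_i(bA)=1$ for all $A$.
For a chamber $d$ of $\Si$, the measure $\prod_if_i(z_i(d))\,\tmu$ is a
probability measure which projects to $\mu$. When the conditioning includes
$z(d)$, an entropy computed in this measure is the $\mu$-integral of an
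information function defined by $\tmu$. It is therefore independent of $d$, and
is unchanged when all the sets involved are translated by an element of $\La$.

\begin{lem}\label{markov}
Let $\al$, $S$ and $S'$ be as in Lemma~\ref{two sectors}, and put
$H=H(\al,\al(p))$. For almost every $z$, the measures $\mu_z^H$ and $\mu_z^S$
have the same image under restriction to $S\cup S'$.
\end{lem}
\begin{proof}
Choose $e\in\La$ in the relative interior of the face of $E$ on which $\al$
vanishes. The sectors $S-je$ increase to $H$ as $j\to\infty$. Fix $k<\al(p)$ and
put $D=(S\cup S')\cap H(\al,k)$. The convex hull of $(S-je)\cup D$ is $D-je$.
Therefore
\[
\ent\bigl(z|_D\bigm|z|_{S-je}\bigr)=\ent\bigl(z|_{D-je}\bigm|z|_{S-je}\bigr)
=\ent\bigl(z|_D\bigm|z|_S\bigr)<\infty .
\]
Letting $j\to\infty$ gives $\ent(z|_D\mid z|_H)=\ent(z|_D\mid z|_S)$. So $z|_D$
and $z|_H$ are conditionally independent given $z|_S$. This holds for every $k$.
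\end{proof}

For almost every $z$, the measures $\mu_z^{H(\al,k)}$ are the normalized
restrictions to balls of a single Radon measure $\nu_z^\al$ on $L_\al(z)$. It is
defined up to a scalar, and its support $\cS_\al(z)$ contains $z$. In the same
way the sectors of direction $C$ give a measure $\nu_z^C$ on $U_C(z)$, with
support $\cS_C(z)$.

Fix an invariant conull set $\cG$ of {\bf good} points, at which these statements
and Lemma~\ref{markov} hold for all roots and sectors. By a countable
intersection we may arrange that, for good $z$, all the measures $\nu_z^\al$ and
$\nu_z^C$ are carried by $\cG$. We shall shrink $\cG$ without comment whenever
another statement has been proved almost everywhere.

Lemmas~\ref{two sectors} and~\ref{markov} give the following invariance property.
If $z,w$ are good, $z\sim_Ew$, and $\al$ is simple for $E$, then
\begin{equation}\label{transfer}
(\pi_E)_*\nu_z^\al\ \text{ is a multiple of }\ \nu_w^\al .
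\end{equation}

\subsection{The Supports}

\begin{lem}\label{product}
In the notation of \S\ref{coordinates},
$\cS_C(z)=\Psi\bigl(\prod_j\cS_{\al_j}(z)\bigr)$ for almost every $z$.
\end{lem}
\begin{proof}
Fix $p\in P$, and put $T_j=p+\overline E_j$ and $H_j=H(\al_j,\al_j(p))$. Then
$H_j$ contains $T_0\cup\dots\cup T_{j-1}$. By Lemma~\ref{markov}, if $w$ has law
$\mu_z^{T_0}$, then $w|_{T_0},\dots,w|_{T_N}$ is a Markov chain. Its $j$th
transition is the image of $\mu_w^{T_{j-1}}$ under restriction to $T_j$.

Now choose the $x_j$ independently, with laws $\mu_z^{H_j}$. By~\eqref{transfer}
and induction, $\psi^{j-1}$ is almost surely good, and the conditional law of
$\psi^j$ is $\mu_{\psi^{j-1}}^{H_j}$. By Lemma~\ref{markov} the restrictions
$\psi^N|_{T_j}=\psi^j|_{T_j}$ form the same Markov chain. These restrictions
determine $\psi^N$, so $\Psi$ carries $\prod_j\mu_z^{H_j}$ to $\mu_z^{T_0}$. As
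$p$ is arbitrary, Lemma~\ref{Psi} gives the result.
\end{proof}

\begin{lem}\label{dense}
Let $I$ be a nonempty set of indices on which the marginal of $\mu$ is
$\prod_{i\in I}m_i$. For almost every $z$ and every root $\al$, the projection of
$\cS_\al(z)$ to $\prod_{i\in I}L_\al(z_i)$ is dense.
\end{lem}
\begin{proof}
By Lemma~\ref{product} it is enough to prove the corresponding statement for
$\cS_C(z)$. We use the notation of \S\ref{measures}. Write $X$ for the
coordinates of $z$ in $I$ and $Y$ for the others, and denote restriction by a
subscript. Let $K$ be the number of extensions of $X_{S_0}$ to $S_{-1}$. Put
\[
b_j=\ent(X_{S_{-1}}\mid X_{S_0},Y_{S_j}),\qquad h=\ent(z_{S_{-1}}\mid z_{S_0}).
\]
The $b_j$ are nondecreasing and at most $\log K$. With $R=R_{-k,0}$, the chain
rule and translation invariance give
\begin{align*}
kh=\ent(z_{S_{-k}}\mid z_{S_0})
&\leq\sum_{j=0}^{k-1}b_j+\ent(Y_R\mid X_R,z_c)\\
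&=\sum_{j=0}^{k-1}b_j+\ent(z_R\mid z_c)-\ent(X_R\mid z_c).
\end{align*}
By the chain rule and martingale convergence, $\ent(z_R\mid z_c)=kh+o(k)$. By the
hypothesis on $I$, $\ent(X_R\mid z_c)\geq k\log K-O(1)$. Hence $b_j\to\log K$.

It follows that, for fixed $k$,
\[
\ent(X_{S_{-k}}\mid X_{S_0},Y_{S_j})=b_j+\dots+b_{j+k-1}\longrightarrow k\log K .
\]
So the conditional law on the left converges in probability to the uniform law on
the $K^k$ extensions of $X_{S_0}$. Almost surely, each extension therefore has
positive conditional probability for some $j$. It then has positive probability
under $\mu_z^{S_j}$, which conditions on less. The same holds with any $S_i$ in
place of $S_0$, and this is the required density.
\end{proof}

\begin{lem}\label{no slices}
For almost every $z$, and all $\al$ and $i$, the set $\{w:w_i=z_i\}$ is null for
$\nu_z^\al$.
\end{lem}
\begin{proof}
For $k\in\al(\La)$ let $F_k(z)$ be the measure of this set under
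$\mu_z^{H(\al,k)}$. The functions $F_k$ all have the same distribution. Within a
ball only countably many of the sets $\{w:w_i=\text{constant}\}$ have positive
measure, and almost every point of such a set is a density point. Thus $F_k$
tends almost everywhere to $0$ or $1$ as $k\to-\infty$. Consequently each $F_k$
takes only the values $0$ and $1$, almost everywhere.

The sets $\{F_k=1\}$ decrease as $k$ increases and have equal measure, so they
coincide modulo null sets. On their intersection the $i$th projection of
$\cS_\al(z)$ is a single point. By Lemma~\ref{dense} they are null.
\end{proof}

\subsection{A Dichotomy}

Let $\cV_\al(z)=\{\ell(z,w):w\in\cS_\al(z)\}$. Since balls are compact, this is a
closed subset of $[-\infty,\infty)^n$.

\begin{lem}\label{invariance}
Let $z$ be good, let $(\al,\be)$ be linked, and define $\ga,\kappa$
by~\eqref{linked}. For all $x\in\cS_\al(z)$ and $y\in\cS_\be(z)$, the map
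$h_{x,y}$ preserves $\nu_z^\ga$. Moreover
\begin{equation}\label{sumset}
\cV_\be(z)\supseteq\cV_\be(z)+\kappa\bigl(\cV_\al(z)+\cV_{-\al}(z)\bigr).
\end{equation}
\end{lem}
\begin{proof}
By~\eqref{transfer} and Fubini's theorem, the points $x$, $y$ and $u=\pi_C(x)$
are good for $\nu_z^\al\times\nu_z^\be$-almost every $(x,y)$. Four further
applications of~\eqref{transfer} show that $h_{x,y}$ then multiplies $\nu_z^\ga$
by a scalar. The scalar is $1$, since an isometry of an ultrametric space
preserves all sufficiently large balls about a given point. By continuity the
invariance holds for all $x,y$ in the supports.

In particular $a(x,y)\in\cS_\ga(z)$. Lemma~\ref{rectangle} gives
$\cV_\ga(z)\supseteq\cV_\be(z)+\kappa\cV_\al(z)$. Combining this with the same
inclusion for the linked pair $(-\al,\ga)$ yields~\eqref{sumset}.
\end{proof}

Call a point of $\cS_\al(z)$ {\bf axial} if it differs from $z$ in exactly one
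coordinate.

\begin{lem}\label{axial}
Either some coordinate is independent of all the others under $\mu$, or for
almost every $z$ none of the sets $\cS_\al(z)$ has an axial point.
\end{lem}
\begin{proof}
Let $z$ be good, and suppose that $x\in\cS_\al(z)$ differs from $z$ only in the
$i$th coordinate. Let $\al\to\ga$, with $\be$ as in~\eqref{linked}. By
Lemma~\ref{rectangle}, the maps $h_{x,y}$ with $y\in\cS_\be(z)$ act only on the
$i$th coordinate. By Lemmas~\ref{rectangle} and~\ref{dense}, their inverses carry
$z_i$ to a dense subset of $L_\ga(z_i)$. They preserve $\nu_z^\ga$. So
$\nu_z^\ga$ is the product of a uniform measure on $L_\ga(z_i)$ and a measure on
the other coordinates. In particular $\cS_\ga(z)$ also has a point differing from
$z$ only in the $i$th coordinate. Following arrows, we find that $\nu_z^\ga$ has
this product form for every root $\ga$.

The set of $z$ for which all the $\nu_z^\ga$ have this form is measurable and
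invariant. If it is null for each $i$, the second alternative holds. Otherwise it
is conull for some $i$, by ergodicity. In that case restrict $\tmu$ to a
relatively compact Borel set in the other coordinates, and project to
$\cF(\D_i)$. By Lemma~\ref{uniform} the result is a multiple of $\tm_i$. Hence
the $i$th coordinate is independent of the others.
\end{proof}

\begin{lem}\label{line}
Let $z$ be good, and suppose that none of its supports has an axial point. For
every root $\al$ there are indices $i\neq j$ and real numbers $\sigma>0$ and
$\tau$ such that
\begin{equation}\label{similar}
\ell(z_j,w_j)=\sigma\,\ell(z_i,w_i)+\tau\qquad\text{for all }w\in\cS_\al(z).
\end{equation}
\end{lem}
\begin{proof}
Choose $\be$ with $(\al,\be)$ linked. Among the vectors in $\cV_\be(z)$ with at
least one finite coordinate, choose $\xi$ with the fewest. Let $J$ be the set of
these coordinates. By hypothesis $|J|\geq2$.

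Let $\cV_{\pm}\subseteq\RR^J$ be the projections of those vectors in
$\cV_{\pm\al}(z)$ whose coordinates are all finite. By Lemma~\ref{no slices},
such vectors come from a dense subset of the support. Thus $\cV_\pm$ contain
vectors all of whose coordinates are as negative as we please. By
Lemma~\ref{dense} they also contain vectors with an arbitrarily large coordinate.
Let $\cV$ be the semigroup generated by $\kappa(\cV_++\cV_-)$. It contains a
vector $e$ with all coordinates negative, and a vector with a positive
coordinate. By~\eqref{sumset}, $\xi+\cV\subseteq\cV_\be(z)$, where the
coordinates outside $J$ remain $-\infty$.

Suppose that $f\in\cV$ has a positive coordinate and is not a multiple of $e$.
Let $\lambda>0$ be maximal such that no coordinate of $e+\lambda f$ is positive.
Some coordinates of $e+\lambda f$ are zero, but not all. The vectors
$\xi+ke+\lfloor k\lambda\rfloor f$ lie in $\cV_\be(z)$, within a bounded distance
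of $\xi+k(e+\lambda f)$. A subsequence converges to a vector whose finite
coordinates form a nonempty proper subset of $J$. This contradicts the choice of
$\xi$.

So every element of $\cV$ with a positive coordinate lies in $\RR e$. Adding a
large multiple of one such element to an arbitrary element shows that
$\cV\subseteq\RR e$. Hence $\cV_+$ lies in a translate of $\RR e$. For distinct
$i,j\in J$ this gives~\eqref{similar} on a dense subset of $\cS_\al(z)$, and
therefore on all of it.
\end{proof}

\begin{prop}\label{pairwise}
If the coordinates are pairwise independent under $\mu$, then
$\mu=m_1\times\dots\times m_n$.
\end{prop}
\begin{proof}
Equation~\eqref{similar} is incompatible with Lemma~\ref{dense} for $I=\{i,j\}$.
By Lemma~\ref{axial}, some coordinate is independent of all the others. The
marginal on the others is again an ergodic, pairwise independent joining, so the
result follows by induction.
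\end{proof}

\begin{prop}\label{graph}
Suppose that $n=2$ and $\mu\neq m_1\times m_2$. For almost every $z$ and every
root $\ga$, the set $\cS_\ga(z)$ is the graph of a homeomorphism
$f_\ga:L_\ga(z_1)\to L_\ga(z_2)$, and $\nu_z^\ga$ projects to a uniform measure
on $L_\ga(z_1)$.
\end{prop}
\begin{proof}
By Lemmas~\ref{axial} and~\ref{line}, a relation of the form~\eqref{similar}
holds on $\cS_\ga(z)$. Let $G$ be the group of pairs of isometries of
$L_\ga(z_1)$ and $L_\ga(z_2)$ which preserve $\nu_z^\ga$. The same relation then
holds for $\ell(w,w')$ whenever $w\in Gz$ and $w'\in\cS_\ga(z)$.

Choose a linked pair $(\al,\be)$ with $s_\al\be=\ga$, and a point
$x\in\cS_\al(z)$ which differs from $z$ in both coordinates. By
Lemma~\ref{invariance}, $Gz$ contains $a(x,y)$ for all $y\in\cS_\be(z)$. By
Lemmas~\ref{rectangle} and~\ref{dense}, both projections of $Gz$ are dense.

Thus $Gz$ is the graph of a bijection between dense subsets which transforms
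levels by an increasing affine map. Since the leaves are complete, it extends to
a homeomorphism $f_\ga$, whose graph lies in $\cS_\ga(z)$. The relation between
points of $Gz$ and points of $\cS_\ga(z)$ shows that the support contains nothing
else. Finally, the projection of $\nu_z^\ga$ is a Radon measure invariant under a
group of isometries with a dense orbit, so it is uniform.
\end{proof}

\section{The Classification of Joinings}

Until Theorem~\ref{main}, $\mu$ is an ergodic joining of $Z_1$ and $Z_2$ other
than the product.

\subsection{An Isomorphism of the Buildings}

\begin{prop}\label{isomorphism}
There are $v\in P$ and a measurable map $z\mapsto g(z)\in I_v$ such that, almost
everywhere,
\begin{enumerate}
\item $z_2=g(z)_vz_1$;
\item for every sector $S$, $g(z)$ is a function of $z|_S$;
\item $g(z)$ is $\La$-invariant, and $g(b_1z_1,b_2z_2)=b_2g(z)b_1^{-1}$ for
$b_i\in\G_i$.
\end{enumerate}
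\end{prop}
\begin{proof}
Let $z$ be good and fix a direction $C$. By Lemma~\ref{product} and
Proposition~\ref{graph}, $\cS_C(z)$ is the graph of a homeomorphism
$F:U_C(z_1)\to U_C(z_2)$. In the coordinates belonging to any minimal gallery
from $C$ to $-C$, it is the product of the maps $f_{\al_j}$. Every direction $E$
lies on such a gallery. So Lemma~\ref{Psi} shows that the formula
\[
g^C\bigl(\psi(E)\bigr)=(F\psi)(E),\qquad\psi\in U_C(z_1),
\]
defines a bijection $g^C:\Om_1\to\Om_2$. It depends only on $\cS_C(z)$, and is
continuous on the set of chambers opposite $z_1(C)$.

Consider a panel of $\D_1^\infty$, and let $\omega$ be its chamber nearest to
$z_1(C)$. For any other chamber $\omega'$ of the panel there is
$\psi\in U_C(z_1)$ with $\omega=\psi(E)$ and $\omega'=\psi(E')$, where $E,E'$ are
adjacent. Hence $g^C$ sends the panel into a panel of the same type. The same
applies to its inverse. Thus $g^C$ is a type-preserving isomorphism
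$\D_1^\infty\to\D_2^\infty$.

We claim that $g^C$ is independent of $C$. Let $\al$ be simple for $C$. If
$\be\neq\al$ is positive on $C$, then the maps $F$ for $C$ and for $s_\al C$ both
restrict to $f_\be$ on $L_\be(z_1)$. So $g^C$ and $g^{s_\al C}$ agree on the
apartment at infinity of $z_1$. They also agree on every chamber containing a
panel of this apartment which is not in the wall of $\al$. Choose a direction for
which neither $\al$ nor $-\al$ is simple, and apply (T1). This proves the claim.
Write $g$ for the common value.

Next we show that $g$ is continuous. For $\nu_z^{-C}$-almost every $w$ we have
$\cS_{-C}(w)=\cS_{-C}(z)$, so that $w$ and $z$ give the same map $g$. Hence $g$
is continuous on the open set of chambers opposite $w_1(C)$. The chambers
$w_1(C)$ which occur are dense among those opposite $z_1(-C)$. For any
$\omega\in\Om_1$, the chambers opposite both $\omega$ and $z_1(-C)$ form a
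nonempty open set. Thus $\omega$ is opposite some $w_1(C)$, and $g$ is continuous
at $\omega$. By compactness $g$ is a homeomorphism.

By (T2), $g$ is induced by a homothety $g(z):\D_1\to\D_2$. Since $Fz_1=z_2$, the
map $z_2^{-1}g(z)z_1$ is a homothety of $\Si$ which is trivial at infinity. By
thickness the walls are the places where the building branches, so this homothety
preserves the set of walls. It is therefore translation by some $v\in P$. Thus
$g(z)\in I_v$ and (1) holds.

For $\psi\in U_C(z_1)$, the marked apartments $F\psi$ and $g(z)_v\psi$ agree at
infinity and on a sector, so they are equal. Hence $(g(z),v)$ is the unique pair
for which $\nu_z^C$ is carried by the graph of $g(z)_v$. This description gives
measurability and (3). It also gives (2), because $\nu_z^C$ is determined by
$z|_S$ for any sector $S$ of direction $C$. Finally $v$ is an invariant function
of $z$, so it is constant.
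\end{proof}

\begin{lem}\label{theta}
The image of $\tmu$ under $z\mapsto(z_1,g(z))$ is $\tm_1\times\theta$, where
$\theta$ is a Radon measure on $I_v$ which is left $\G_2$-invariant and right
$\G_1$-invariant.
\end{lem}
\begin{proof}
The image is a Radon measure, by Proposition~\ref{isomorphism}(1). For a
half-space $H$, parts (1) and (2) of that proposition show that $z|_H$ and
$(z_1|_H,g(z))$ generate the same $\sigma$-algebra. By Proposition~\ref{graph}
the conditional law of $z_1$ given this $\sigma$-algebra is uniform. Restrict
$g(z)$ to a relatively compact Borel subset of $I_v$ and apply
Lemma~\ref{uniform}. This gives the product form. The invariance follows from
Proposition~\ref{isomorphism}(3).
\end{proof}

\subsection{Commensurability}

We now play two facts against each other. The isomorphism $g(z)$ can be read from
a single sector. On the other hand, two different isomorphisms agree only on a
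convex set, and a random apartment leaves such a set quickly.

\begin{prop}\label{atom}
The measure $\theta$ has an atom.
\end{prop}
\begin{proof}
Suppose not, so that the diagonal is null for $\theta\times\theta$. Let $\cM$ be
the space of triples $(A,g,g')$, where $A$ is a chamber of $\D_1$ and
$g,g'\in I_v$, modulo the action
\[
(b_1,b_2)(A,g,g')=(b_1A,\,b_2gb_1^{-1},\,b_2g'b_1^{-1})
\]
of $\G_1\times\G_2$. Give $\cM$ the measure induced by counting measure and
$\theta\times\theta$. Then $L^2(\cM)=\widehat\cH$ for the $\G_1$-module
$\cH=L^2(\G_2\backslash(I_v\times I_v))$, and Lemma~\ref{gap} applies. Here $\Pi$
is the conditional expectation onto the square integrable functions which do not
depend on $A$.

The set $D=\{(A,g,g'):gA=g'A\}$ has finite measure. Let $\chi$ be its
characteristic function, and put $\delta=\Pi\chi$. We claim that
$\delta\leq\frac12$ almost everywhere.

Fix $\varepsilon>0$. The set $\cE=\{\delta>\frac12+\varepsilon\}$ has finite
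measure and does not depend on $A$. Let $f$ be the characteristic function of
$\cE\setminus D$. The chambers on which $g$ and $g'$ agree form a convex set. So
if they disagree at $\ph(c)$, they disagree at one of the two chambers
$\ph(c\pm kt)$. Hence $f\leq M^kf+M^{*k}f$. Taking the inner product with $f$ and
letting $k\to\infty$ gives
\[
\int f\leq2\|\Pi f\|^2=2\int_\cE(1-\delta)^2
\leq(1-2\varepsilon)\int_\cE(1-\delta)=(1-2\varepsilon)\int f .
\]
Thus $f=0$, which means that $g=g'$ almost everywhere on $\cE$. So $\cE$ is null,
and the claim is proved.

For $u$ in the range of $\Pi$ we have
$\|\chi u\|^2=\int\delta|u|^2\leq\frac12\|u\|^2$. By duality,
$\|\Pi f\|^2\leq\frac12\|f\|^2$ for every $f\in L^2(\cM)$ supported in $D$. With
$\lambda=\|M-\Pi\|<1$, such an $f$ satisfies
\[
\|Mf\|^2\leq\|\Pi f\|^2+\lambda^2\bigl(\|f\|^2-\|\Pi f\|^2\bigr)
\leq\tfrac12(1+\lambda^2)\|f\|^2 .
\]
Therefore $\langle(\chi M)^k\chi,\chi\rangle$ decays exponentially in $k$.

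For a finite convex set $R\subset\Si$, put
\[
\theta_R(z)=\theta\{g':g'=g(z)\text{ on }z_1(R)\}.
\]
By Lemma~\ref{theta}, $\int\theta_{R_{0,k}}\,d\mu$ is a constant multiple of
$\langle(\chi M)^k\chi,\chi\rangle$. Jensen's inequality now gives
\begin{equation}\label{positive}
\liminf_{k\to\infty}\frac1k\int-\log\theta_{R_{0,k}}\,d\mu>0 .
\end{equation}

On the other hand, translation invariance gives
\[
\int-\log\theta_{R_{0,k}}\,d\mu=\int-\log\theta_c\,d\mu
+\sum_{j=0}^{k-1}\int-\log\frac{\theta_{R_{-1,j}}}{\theta_{R_{0,j}}}\,d\mu .
\]
The first term is finite, since $\theta_c$ takes finitely many values and is
positive almost everywhere. The $j$th term of the sum is the conditional entropy
of the restriction of $g(z)$ to $z_1(R_{-1,0})$, given $z_1$ and the restriction
of $g(z)$ to $z_1(R_{0,j})$. As $j\to\infty$ these data determine $z$ on a
sector, and hence determine $g(z)$ by Proposition~\ref{isomorphism}(2). So the
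terms tend to zero. This contradicts~\eqref{positive}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $\G_1,\dots,\G_n$ be type-preserving cocompact lattices on thick, locally
finite buildings of the same irreducible affine type, of dimension at least two.
Let $(Z_i,m_i)$ be their apartment shifts, for any subgroup $\La$ of finite index
in $Q$.
\begin{enumerate}
\item The ergodic joinings of $Z_1$ and $Z_2$ are precisely $m_1\times m_2$ and
the measures $\mu_{g,v}$, where $(g,v)$ is a commensuration.
\item A joining of $Z_1,\dots,Z_n$ whose coordinates are pairwise independent is
the product measure.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\mu$ be an ergodic joining other than the product, and let $g$ be an
atom of $\theta$. The elements of $\G_2g\G_1$ are atoms of equal mass. Since
$\theta$ is Radon and $\G_2\backslash I_v$ is compact, $\G_2\backslash\G_2g\G_1$
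is finite. Thus $\G_1\cap g^{-1}\G_2g$ has finite index in $\G_1$. Being
cocompact, it also has finite index in $g^{-1}\G_2g$. So $(g,v)$ is a
commensuration. By Lemma~\ref{theta}, $\mu$ dominates a positive multiple of
$\mu_{g,v}$, and ergodicity gives $\mu=\mu_{g,v}$.

(2) The measures $m_i$ and $m_i\times m_j$ are ergodic. Hence almost every
ergodic component of the joining is again a pairwise independent joining, and
Proposition~\ref{pairwise} applies to it.
\end{proof}

\section{Some Factor Maps and Algebras}\label{applications}

\subsection{Factors of an Apartment Shift}

\begin{lem}\label{free}
If $(g,v)$ and $(g',v')$ are distinct commensurations, then
$g_v\ph\neq g'_{v'}\ph$ for almost every $\ph$.
\end{lem}
\begin{proof}
The joining $\mu=\mu_{g,v}$ has finite fibres over $Z_1$, so it is not the
product. Let $g(z)$ and $v_0$ be given by Proposition~\ref{isomorphism}. The
measure $\tmu$ dominates a multiple of the image of $\tm_1$ under
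$\ph\mapsto(\ph,g_v\ph)$. Put $z=(\ph,g_v\ph)$, and recall that $g(z)$ depends
only on the restriction of $z$ to a sector. It follows that, for almost every
$\ph$, we have $g(z)_{v_0}\psi=g_v\psi$ for almost every $\psi\in U_C(\ph)$. By
continuity this holds for every $\psi\in U_C(\ph)$. So $g(z)=g$ and $v_0=v$.

If $g_v\ph=g'_{v'}\ph$ on a set of positive measure, then the ergodic joinings
$\mu_{g,v}$ and $\mu_{g',v'}$ are not mutually singular. They are therefore
equal, and the preceding paragraph gives $(g,v)=(g',v')$.
\end{proof}

\begin{cor}\label{maps}
Every measure-preserving $\La$-equivariant map $Z_1\to Z_2$ agrees almost
everywhere with a map $\G_1\ph\mapsto\G_2g_v\ph$, where $g\in I_v$ and
$g\G_1g^{-1}\subseteq\G_2$. It is an isomorphism if and only if
$g\G_1g^{-1}=\G_2$.
\end{cor}
\begin{proof}
The graph of the map carries an ergodic joining other than the product. By
Theorem~\ref{main} this joining is some $\mu_{g,v}$. For $b\in\G_1$ we then have
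$\G_2(gb)_v\ph=\G_2g_v\ph$ almost everywhere, and Lemma~\ref{free} gives
$gb\in\G_2g$. By the same lemma, almost every fibre of the map has
$[\G_2:g\G_1g^{-1}]$ points.
\end{proof}

The passage from joinings to factors in the next proof follows a standard
pattern; compare~\cite{dJR}.

\begin{cor}\label{factors}
Every nontrivial measurable factor of the apartment shift of $\G$ is, up to
isomorphism, the natural map $Z_\G\to Z_{\G'}$ for a lattice $\G'$ containing
$\G$. In particular, the apartment shift of a maximal lattice has no proper
nontrivial factor.
\end{cor}
\begin{proof}
Let $\pi:Z_\G\to Y$ be a factor map, and let $\mu$ be the relatively independent
self-joining over $Y$. A lattice is finitely generated and has trivial
centralizer in the automorphism group of $\D$. There are therefore only countably
many commensurations. By Theorem~\ref{main}, $\mu$ is a countable convex
combination of $m\times m$ and joinings $\mu_{g,v}$. If $m\times m$ occurs, then
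$Y$ has an atom, and mixing forces $Y$ to be trivial.

Otherwise, let $G$ be the group of commensurations $(g,v)$ such that
$\pi(g_v\ph)=\pi(\ph)$ almost everywhere. It contains $\G\times\{0\}$, and $\mu$
is carried by the graphs of its elements. So the conditional measures on the
fibres of $\pi$ are atomic. By ergodicity they are uniform on sets of a fixed
finite size $k$. Lemma~\ref{free} shows that $\G$ has index at most $k$ in $G$.
The homomorphism $(g,v)\mapsto v$ then has finite image in $P$, and is therefore
trivial. Thus $G$ is a lattice $\G'$, and the fibres of $\pi$ are those of
$Z_\G\to Z_{\G'}$.
\end{proof}

\subsection{Algebras From Triangle Groups}

Now let $\G$ be the $\tilde A_2$ group of a triangle presentation~\cite{CMSZ},
with building $\D$ and base vertex $o$. Here $P\cong\ZZ^2$, and $\G$ acts by
type-rotating automorphisms. Let $\cF^{\mathrm{tr}}$ be the space of
type-rotating isometric embeddings $\Si\to\D$. Then
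$Z=\G\backslash\cF^{\mathrm{tr}}$ is the space of labellings of an apartment by
generators of $\G$, and all of $P$ acts on it. As a $Q$-space it is the apartment
shift of the type-preserving subgroup $\G_0$, which has index three.

The space $\Om^{\mathrm{op}}$ of pairs of opposite chambers at infinity is
$\cF^{\mathrm{tr}}/P$, and inherits a measure class from $\tm$. Put
\[
N_\G=L^\infty(\Om^{\mathrm{op}})\rtimes\G .
\]
For $\omega\in\Om$ and vertices $x,y$, let $\mathbf b_\omega(x,y)\in P$ be the
vector-valued Busemann cocycle. The torus $\widehat P$ acts on $N_\G$ by the
{\bf gauge action}. A character $\zeta$ fixes $L^\infty(\Om^{\mathrm{op}})$, and
multiplies the unitary corresponding to $b\in\G$ by the function
$(\omega,\omega')\mapsto\zeta(\mathbf b_\omega(o,bo))$.

\begin{cor}\label{gauge}
For every $\tilde A_2$ group $\G$, the algebra $N_\G$ is the hyperfinite factor
of type $\mathrm{II}_\infty$. For two such groups $\G$ and $\G'$ the following
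are equivalent.
\begin{enumerate}
\item The gauge actions on $N_\G$ and $N_{\G'}$ are cocycle conjugate.
\item The $\ZZ^2$-actions on $Z$ and $Z'$ are measurably isomorphic.
\item A bijection of the generators carries one triangle presentation onto the
other.
\end{enumerate}
\end{cor}
\begin{proof}
The commuting actions of $\G$ and $P$ on $\cF^{\mathrm{tr}}$ are each free and
proper. So $N_\G$ is stably isomorphic to $L^\infty(Z)\rtimes P$. The action of
$P$ on $Z$ is ergodic, and it is essentially free by Lemma~\ref{free}. Thus
$N_\G$ is a hyperfinite factor of type $\mathrm{II}$. It contains the von Neumann
algebra of the nonamenable group $\G$, so it is not finite.

Clearly (3) implies (1). The Busemann cocycle identifies $\cF^{\mathrm{tr}}$ with
the skew product $\Om^{\mathrm{op}}\times P$. Hence
\[
N_\G\rtimes\widehat P\cong L^\infty(\cF^{\mathrm{tr}})\rtimes\G
\cong L^\infty(Z)\,\overline\otimes\,B(\ell^2\G),
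\]
and the dual action on the centre is the shift. So (1) gives a nonsingular
isomorphism of the shifts. By ergodicity it preserves the probability measures,
which proves (2).

Assume (2). By Corollary~\ref{maps} the isomorphism is induced by some $g_v$,
where $g$ is type-rotating and $g\G_0g^{-1}=\G_0'$. Let $e\in P$ generate $P/Q$.
Choose $b\in\G$ and $b'\in\G'$ which rotate types as translation by $e$ does.
Translation by $-e$ on $Z$ and $Z'$ is induced by $b_e$ and $b'_e$. Equivariance
and Lemma~\ref{free} give $gb\in\G_0'b'g$, and so $g\G g^{-1}=\G'$. After
multiplying $g$ by an element of $\G'$ we may assume that it preserves the base
vertices. Conjugation by $g$ then carries generators to generators and triangle
relations to triangle relations. This is (3).
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Theorem~\ref{main} fails in dimension one, where the shift of a
torsion-free lattice is Bernoulli. It also fails for reducible buildings, as a
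product of two such lattices shows.
\item Suppose that an $\tilde A_2$ group is its own commensurator among the
type-rotating automorphisms of its building. By Theorem~\ref{main}, the only
ergodic self-joinings of its $\ZZ^2$-shift are the product and the graphs of
translations, although each regular translation is Bernoulli.
\item The hypothesis that the marginals are the measures $m_i$ enters through
Lemma~\ref{dense}. We make no claim about arbitrary invariant measures, and in
particular none about those for which every translation has zero entropy.
\end{enumerate}
\end{remarks}

\end{document}
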